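\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\sE}{\mathscr{E}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
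\DeclareMathOperator{\End}{End}

\title[Viehweg hyperbolicity over uniruled bases]{Sharp forms of Viehweg's hyperbolicity conjecture over uniruled bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A non-isotrivial family of curves of genus at least two over $\bP^1$ has at least three singular fibers. Viehweg's hyperbolicity conjecture extends this to higher dimensions: if a family of maximal variation over a projective manifold $B$ is smooth, with semi-ample canonical sheaves, away from a divisor $\Delta$, then $K_B+\Delta$ is big. Patakfalvi proved it when $\Delta$ is empty or $B$ is not uniruled \cite{Pat12}. Campana and P\u{a}un settled the general case \cite{CP19}, and Popa and Schnell allowed all fibers with good minimal models \cite{PS17}. There are now versions for arbitrary variation, pairs, singular fibers and stacks \cite{Taj20,WW23,Par22,CMZ26}, and Arakelov inequalities comparing $K_B+\Delta$ with invariants of the family \cite{KT22}.

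If $B$ is not uniruled, then $K_B$ is pseudo-effective, so $K_B+c\Delta$ is big for every $c>0$. We ask how large $\Delta$ has to be when $B$ is uniruled. On $\bP^d$ the conjecture says that $\deg\Delta\geq d+2$. We show that the optimal bound is $2d+1$. This follows from an inequality that holds on every base, under the hypotheses of Popa and Schnell alone. We work over $\bC$, in the following setting.

\begin{notation}
\label{not:base}
Let $B$ be a projective manifold of dimension $d>0$ and $U\subseteq B$ a dense open set. Let $\Delta$ be the reduced divisor formed by the codimension one components of $B\setminus U$. It need not have normal crossings.
\end{notation}

\begin{notation}
\label{not:family}
With $U$ as in Notation \ref{not:base}, let $f:X\to U$ be a smooth projective morphism with connected fibers and maximal variation. We assume that the geometric generic fiber has a good minimal model, as it does if its canonical sheaf is semi-ample or big.
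\end{notation}

A non-constant morphism $h:\bP^1\to B$ is \emph{free} if $h^*T_B\cong T_h^+\oplus\sO^{\oplus(d-r)}$ with $T_h^+$ ample of rank $r$, and \emph{very free} if $r=d$. By a \emph{general free curve} we mean a general member of an irreducible component of the space of free morphisms. It avoids any given closed set of codimension two \cite[II.3.7]{Kol96}, and it meets $\Delta$ transversally.

\begin{thm}
\label{thm:curves}
In the setting of Notation \ref{not:family}, let $h$ be a general free curve on $B$, and let $r$ be the rank of $T_h^+$. Then $h^*\Omega_B(\log\Delta)$ is nef, and at least $r$ of its line bundle summands are ample. In particular
\[
\deg h^*(K_B+\Delta)\geq r,
\]
and $h^*\Omega_B(\log\Delta)$ is ample if $h$ is very free.
\end{thm}

Bigness of $K_B+\Delta$ gives only $1$ in place of $r$. The theorem also supports the expectation, raised alongside the conjecture in \cite{Vie01,VZ02}, that $\Omega_B(\log\Delta)$ is weakly positive.

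\begin{cor}
\label{cor:projective}
In the setting of Notation \ref{not:family}, if $B=\bP^d$, then $\deg\Delta\geq 2d+1$.
\end{cor}

Next, we show that in two situations a third of the boundary is superfluous in Viehweg's conjecture.

\begin{thm}
\label{thm:twothirds}
In the setting of Notation \ref{not:family}, assume one of the following.
\begin{enumerate}
\item\label{itm:base} $B$ has Picard number one, or it is a rational homogeneous space.
\item\label{itm:torelli} $B\setminus U$ is a simple normal crossing divisor, and some $R^if_*\bZ$ has unipotent local monodromy and generically immersive period map.
\end{enumerate}
Then $K_B+\frac23\Delta$ is pseudo-effective, and $K_B+c\Delta$ is big for all $c>\frac23$.
\end{thm}

Case \eqref{itm:torelli} includes families of curves, abelian varieties and Calabi--Yau manifolds that are semistable in codimension one. The constants $r$, $2d+1$ and $\frac23$ are optimal in every dimension (Example \ref{ex:sharp}). One would like to have Theorem \ref{thm:twothirds} with neither assumption, but that statement is false: there is a family of K3 surfaces over a threefold for which $K_B+\frac7{10}\Delta$ is not big (Example \ref{ex:counter}). We do not decide whether some coefficient $c<1$ works for all families over all bases.

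The proof of Theorem \ref{thm:curves} is a rigidity argument based on the Higgs sheaves of Viehweg and Zuo. The link between rigidity and the length of the iterated Kodaira--Spencer map comes from \cite{VZ02,LTYZ}. Our use of the maximum principle is modeled on Deng's generic Torelli theorem for these sheaves \cite{Den22}. The nefness assertion is closely related to the rigidity of pointed curves in moduli spaces proved in \cite{JLSZ}. Case \eqref{itm:torelli} of Theorem \ref{thm:twothirds} refines Zuo's theorem that $K_B+\Delta$ is big in that situation \cite{Zuo00}. Its proof splits the monodromy group into simple factors, as is done for non-rigid families in \cite{CHSZ}.

\section{Technicalities}

We begin with the construction of Viehweg and Zuo, in the generality of Popa and Schnell and in the form used in \cite{PTW19,Den22}.

\begin{lem}[{\cite{VZ02}, \cite{PS17}, \cite[\S2 and Appendix]{PTW19}}]
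\label{lem:VZ}
In the setting of Notation \ref{not:family}, there is a birational morphism $B'\to B$ from a projective manifold, with the following data on $B'$.
\begin{enumerate}
\item A simple normal crossing divisor $\Delta'+S$, where $\Delta'$ agrees with $\Delta$ away from the exceptional locus.
\item A big line bundle $\sL$.
\item The graded Higgs bundle $(\sE,\theta)$ of the canonical extension, with residues in $[0,1)$, of a polarized variation of Hodge structure on $B'\setminus(\Delta'\cup S)$.
\item Morphisms $\tau_j:\Sym^jT_{B'}(-\log\Delta')\to\sG:=\sL^{-1}\otimes\sE$ for $j\geq0$, with $\tau_0\neq0$ and $\tau_j=0$ for $j\gg0$, such that away from $\Delta'\cup S$
\[
\tau_{j+1}(v\,w_1\cdots w_j)=\theta_v\,\tau_j(w_1\cdots w_j).
\]
\end{enumerate}
\end{lem}

Fix an ample line bundle $A$ on $B'$ with a positively curved metric. We measure tangent vectors with its curvature form. Thus $\partial_t\partial_{\bar t}\log|a\circ\gamma|^2=-|\gamma'|^2$ for a local generator $a$ of $A$ and a holomorphic disc $\gamma$. The next lemma is standard; compare \cite{PTW19,Den22}.

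\begin{lem}
\label{lem:metric}
There are a number $\varepsilon>0$, a dense Zariski open set $B^\circ\subseteq B'\setminus(\Delta'\cup S)$ and a smooth Hermitian metric on $\sG|_{B^\circ}$ with the following properties. The norm, extended by zero, is continuous on the total space of $\sG$. For every holomorphic disc $\gamma$ in $B^\circ$ and every nowhere vanishing holomorphic section $\sigma$ of $\gamma^*\sG$,
\begin{equation}
\label{eq:curvature}
\partial_t\partial_{\bar t}\log|\sigma|^2\ \geq\ \varepsilon|\gamma'|^2-\frac{|\theta_{\gamma'}\sigma|^2}{|\sigma|^2}.
\end{equation}
\end{lem}

\begin{proof}
Write $\sL^{m}\cong A(G)$ with $m>0$ and $G\geq\Delta'+S$. Put $B^\circ=B'\setminus G$ and $\varepsilon=1/m$. Over $B^\circ$ the metric of $A$ induces one on $\sL^{-1}$. Locally it is a smooth metric times $|g|^{2/m}$, where $g$ is an equation of $G$. Take its product with the Hodge metric. The Hodge norms of local sections of $\sE$ grow at most like powers of logarithms along $\Delta'+S$ \cite{CKS86}, and continuity follows. By Griffiths' formula, the curvature of $\sE$ satisfies $\langle\Theta(v,\bar v)e,e\rangle=|\theta_ve|^2-|\theta_v^*e|^2\leq|\theta_ve|^2$. This gives \eqref{eq:curvature}.
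\end{proof}

The rest of the section is needed only for case \eqref{itm:torelli} of Theorem \ref{thm:twothirds}.

\begin{lem}[{\cite[Theorem 1.1]{Fuj22}}]
\label{lem:length}
Let $(P,\Theta)$ be a log canonical pair and $\varphi:P\to T$ a projective surjective morphism with $-(K_P+\Theta)$ $\varphi$-ample. Let $\xi$ be a Cartier divisor such that $K_P+\Theta+t\xi$ is $\varphi$-numerically trivial for some $t>0$. Then every positive dimensional component of a fiber of $\varphi$ has dimension at least $t-1$.
\end{lem}

From it we derive an adjunction statement for vector bundles. Pull-backs are omitted from the notation.

\begin{lem}
\label{lem:adjoint}
Let $g:Y\to Z$ be a surjective morphism of projective manifolds with connected fibers, with $q:=\dim Z>0$. Let $N$ be a nef divisor and $\sQ$ a nef vector bundle of rank $q$ on $Y$. Assume that
\begin{itemize}
\item[(i)] on a very general fiber of $g$, the divisor $K_Y+N$ is pseudo-effective and $\det\sQ$ is numerically trivial;
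\item[(ii)] $\sQ$ is ample on every rational curve through a very general point of $Y$ that is not contracted by $g$.
\end{itemize}
Then $K_Y+N+2\det\sQ$ is pseudo-effective.
\end{lem}

\begin{proof}
By \cite{BDPP13} it is enough to show that this divisor is non-negative on each movable curve class $\alpha$. Let $\sR$ be the last quotient in the Harder--Narasimhan filtration of $\sQ$ with respect to $\alpha$ \cite{GKP16}. It is torsion free and semistable, say of rank $p$ and slope $\mu$, and $q\mu\leq\det\sQ\cdot\alpha$. Choose a smooth birational model $Y'\to Y$ on which the pull-back of $\sR$ modulo torsion is a vector bundle $\sR'$. Let $P=\bP(\sR')$ be its space of rank one quotients, with tautological class $\xi$. Both $\xi$ and $\det\sR'$ are nef. Set
\begin{equation}
\label{eq:D}
D:=K_P+N+2q\,\xi=K_{Y'}+N+\det\sR'+(2q-p)\,\xi.
\end{equation}

\emph{Step 1: the numerical dimension of $\xi$ is at most $2q-1$.}
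By (i), the numerical dimension of $\det\sQ$ is at most $q$ \cite{BCE02}. Let $H$ be ample on $Y$. The $H$-degree of a Chern monomial of $\sQ$ of degree $j$ lies between $0$ and that of $c_1(\sQ)^j$ \cite[Corollary 2.6]{DPS94}. So the Segre classes of $\sQ$ of degree greater than $q$ have $H$-degree zero. Hence, if $\xi_0$ is the tautological class of $\bP(\sQ)$, then $\xi_0^{2q}$ has degree zero with respect to the ample class $\xi_0+H$. The claim follows because $\xi$ is the pull-back of $\xi_0$.

\emph{Step 2: $D$ is pseudo-effective.}
Suppose not. Choose an ample $\bQ$-divisor $A'$ on $P$ such that $D+A'$ is not pseudo-effective, and a klt boundary $\Theta\sim_{\bQ}N+A'$. As $\Theta+2q\xi$ is ample, there is a $(K_P+\Theta+2q\xi)$-minimal model program $P=P_0\dashrightarrow\dots\dashrightarrow P_e$ ending with a Mori fiber space $P_e\to T$ \cite{BCHM10}.

We show inductively that $(P_i,\Theta_i)$ is klt, that $\xi_i$ is nef and Cartier with the same pull-back as $\xi$ on a common resolution, and that $\xi_i$ is zero on the ray $R$ contracted next. Given the first two assertions, $R$ is $(K_{P_i}+\Theta_i)$-negative. If $\xi_i\cdot R>0$, then $K_{P_i}+\Theta_i+t\xi_i$ vanishes on $R$ for some $t>2q$. By Lemma \ref{lem:length}, $\xi_i$ is then ample on a subvariety of dimension greater than $2q-1$, contrary to Step 1. So $\xi_i\cdot R=0$. By the contraction theorem $\xi_i$ descends to a Cartier divisor, and the induction continues.

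Let $\hat P$ be a common resolution of $P$ and $P_e$, and $F$ a very general fiber of $\hat P\to T$. Then $F$ is rationally connected \cite{Zha06} and $\xi|_F\equiv0$. Also $(D+A')|_F$ is not pseudo-effective, since its push-forward to the fiber of $P_e\to T$ is anti-ample. On every rational curve in $F$, the bundle $\sQ$ has the degree zero quotient $\xi$. Therefore, by (ii), $F$ maps to a point of $Z$.

On the other hand, $D$ is pseudo-effective on a very general fiber of $P\to Z$, by (i) and \eqref{eq:D}. So $D+A'$ is big over $Z$, and it is $\bQ$-linearly equivalent to an effective divisor plus a pull-back from $Z$. Thus $(D+A')|_F$ is pseudo-effective, a contradiction.

\emph{Step 3: conclusion.}
For rational $\eta>0$, the divisor $D+\eta(\xi+H)$ is big. For sufficiently divisible $m$, a section of its $m$-th multiple gives a non-zero map
\[
\sO_Y\bigl(-m(K_Y+N+\det\sR+\eta H)\bigr)\longrightarrow\bigl(\Sym^{m(2q-p+\eta)}\sR\bigr)^{**}.
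\]
The target is $\alpha$-semistable \cite[Theorem 4.2]{GKP16}. Hence
\[
-(K_Y+N+\eta H)\cdot\alpha-p\mu\leq(2q-p+\eta)\mu.
\]
Letting $\eta\to0$, we get $-(K_Y+N)\cdot\alpha\leq2q\mu\leq2\det\sQ\cdot\alpha$.
\end{proof}

Last, we collect the known facts from Hodge theory that we use.

\begin{lem}
\label{lem:hodge}
Let $\bV$ be a polarizable integral variation of Hodge structure, with unipotent local monodromy, on the complement of a simple normal crossing divisor in a projective manifold. Let $(\sE,\theta)$ be the graded Higgs bundle of its canonical extension.
\begin{itemize}
\item[(a)] The dual of a subbundle of $\sE$ killed by $\theta$ is nef \cite{Zuo00}, \cite[Theorem 1.8]{Bru18}, \cite[Corollary 1.6]{FF19}.
\item[(b)] Over a curve, a line subbundle of $\sE$ of degree zero killed by $\theta$ comes from a rank one local subsystem of $\bV_{\bC}$ \cite{Sim90}.
\item[(c)] The identity component of the Zariski closure of the monodromy group is semisimple, and it is a normal subgroup of the generic Mumford--Tate group \cite{And92}.
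\item[(d)] The period map is a dominant algebraic morphism followed by a closed analytic embedding \cite[Theorem 1.1]{BBT23}.
\end{itemize}
\end{lem}

\section{The proof of Theorem \ref{thm:curves}}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
A general free curve lies in the locus over which the morphism $B'\to B$ of Lemma \ref{lem:VZ} is an isomorphism. So we may replace $(B,\Delta)$ by $(B',\Delta')$. Let $H$ be the given component of the space of free morphisms. It is smooth, with $T_hH=H^0(h^*T_B)$. We will prove that for general $h\in H$,
\begin{equation}
\label{eq:key}
H^0\bigl(h^*T_B(-\log\Delta)\bigr)\cap H^0(T_h^+)=0\quad\text{inside } H^0(h^*T_B).
\end{equation}
This suffices. Indeed, $H^0(h^*T_B(-\log\Delta))$ then embeds into the space of sections of the trivial bundle $h^*T_B/T_h^+$. So its non-zero elements vanish nowhere, and its dimension is at most $d-r$. That is, $h^*T_B(-\log\Delta)$ has no positive summand and at most $d-r$ trivial ones.

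\emph{Step 1: a section killed by the positive directions.}
Let $z$ be the coordinate on $\bA^1\subseteq\bP^1$. For $(z,h)\in\bA^1\times H$ with $h(z)\notin\Delta$, put
\[
\sigma_j(z,h):=\tau_j\bigl(h'(z)^j\bigr)\in\sG|_{h(z)}.
\]
The evaluation map is dominant, so $\sigma_0\not\equiv0$. Let $k$ be the largest index with $\sigma_k\not\equiv0$, and write $\sigma=\sigma_k$. We claim that
\begin{equation}
\label{eq:killed}
\theta_v\,\sigma(z,h)=0\qquad\text{if } h(z)\in B^\circ \text{ and } v\in T_h^+|_z .
\end{equation}
Fix $z$ and $x=h(z)$. The members of $H$ sending $z$ to $x$ form a submanifold $H_x$. Its tangent space at $h$ consists of the sections of $T_h^+$ vanishing at $z$. The differential at $h$ of the map $H_x\to T_xB$, $\tilde h\mapsto\tilde h'(z)$, takes such a section to its derivative at $z$. As $T_h^+$ is ample, the image of this differential is $T_h^+|_z$. By the choice of $k$, the polynomial map $w\mapsto\tau_{k+1}(w^{k+1})$ on $T_xB$ vanishes on the image of $H_x$. Differentiating gives $\tau_{k+1}(v\,h'(z)^k)=0$ for all $v\in T_h^+|_z$, which is \eqref{eq:killed}. Note that $h'(z)$ itself lies in $T_h^+|_z$, since $T_{\bP^1}$ is ample.

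\emph{Step 2: fixing the punctures.}
Let $s=\deg h^*\Delta$. Shrink $H$ so that all its members are transversal to $\Delta$, meet $B^\circ$, satisfy $\sigma(\cdot,h)\not\equiv0$, and give the same splitting type of $h^*T_B$. Consider
\[
\delta:H\to\Sym^s\bP^1,\qquad h\mapsto h^*\Delta.
\]
By transversality, $\ker d_h\delta=H^0(h^*T_B(-\log\Delta))$. Shrink $H$ further so that the rank of $d\delta$ and the dimension of the intersection in \eqref{eq:key} are constant. Suppose, for a contradiction, that this dimension is positive.

Let $W$ be a connected component of a non-empty fiber of $\delta$. It is a smooth quasi-projective variety, and
\begin{equation}
\label{eq:contra}
T_hW\cap H^0(T_h^+)\neq0\qquad\text{for every } h\in W.
\end{equation}
The set $V:=\bA^1\setminus h^{-1}(\Delta)$ is the same for all $h\in W$. With the norm of Lemma \ref{lem:metric}, $|\sigma|$ is a continuous function on $V\times W$. By \eqref{eq:curvature} and \eqref{eq:killed} with $v=h'(z)$, the function $\log|\sigma(\cdot,h)|$ is subharmonic where it is finite. Hence it is subharmonic on $V$.

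\emph{Step 3: for each $z_0\in V$, the function $|\sigma(z_0,\cdot)|$ is bounded on $W$.}
It is enough to bound it along a subsequence of an arbitrary sequence $h_n\in W$. In a projective embedding of $B$, the $h_n$ are given by tuples of polynomials of bounded degree. Normalize the coefficient vectors and pass to a convergent subsequence. Then $h_n$ converges to a map $h_\infty$, locally uniformly outside a finite set. Choose a circle $\Gamma$ around $z_0$ that misses this set and bounds a closed disc in $V$.

Let $\zeta\in\Gamma$. Take rational functions $x_1,\dots,x_d$ on $B$ that form local coordinates at $h_\infty(\zeta)$, with $\Delta$ given there by $x_1\cdots x_l=0$, where $l\geq0$. For large $n$, the $x_i\circ h_n$ are rational functions of bounded degree, and they are holomorphic and uniformly bounded on a small disc $D_\zeta\subseteq V$ around $\zeta$. So their derivatives are uniformly bounded on a smaller disc. For $i\leq l$ they have no zeros in $D_\zeta$. Their logarithmic derivatives are then sums of a bounded number of terms $\pm1/(z-b)$ with $b\notin D_\zeta$, and these too are uniformly bounded on the smaller disc.

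Finitely many such discs cover $\Gamma$. Therefore the vectors $h_n'(z)$, for $z\in\Gamma$, stay in a compact subset of the total space of $T_B(-\log\Delta)$. So $|\sigma(\cdot,h_n)|$ is uniformly bounded on $\Gamma$, and by subharmonicity also at $z_0$.

\emph{Step 4: the maximum principle.}
Fix $h_0\in W$ and choose distinct points $z_1,\dots,z_m\in V$ with $|\sigma(z_i,h_0)|\neq0$. For $m$ large, the map
\[
e:W\to B^m,\qquad h\mapsto(h(z_1),\dots,h(z_m)),
\]
is injective, and so is its differential. Thus $e$ is birational onto the closure $\overline W$ of its image. The conditions $|\sigma(z_i,h)|\neq0$ define a non-empty Zariski open set $W^\circ\subseteq W$. So for some $\ell>0$ there is a section $a$ of $(A\boxtimes\dots\boxtimes A)^{\ell}$, not identically zero on $\overline W$, such that $e$ identifies $\overline W\setminus\{a=0\}$ with an open subset of $W^\circ$. On this subset define
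\[
\Phi(h):=|a(e(h))|^{\varepsilon/\ell}\prod_{i=1}^m|\sigma(z_i,h)|^2 .
\]
By Step 3, $\Phi$ extends by zero to a continuous function on the compact space $\overline W$. Hence it attains a positive maximum at some $h\in W^\circ$.

By \eqref{eq:contra} there is a non-zero $v\in T_hW\cap H^0(T_h^+)$. Take a holomorphic disc in $W$ through $h$ with derivative $v$ at $t=0$. By \eqref{eq:killed} we have $\theta_{v(z_i)}\sigma(z_i,h)=0$ for all $i$. So \eqref{eq:curvature} gives, along this disc,
\[
\partial_t\partial_{\bar t}\log\Phi\,\big|_{t=0}\ \geq\ \Bigl(\varepsilon-\frac\varepsilon2\Bigr)\sum_{i=1}^m|v(z_i)|^2\ >\ 0 .
\]
This is impossible at a maximum, and \eqref{eq:key} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:projective}]
Lines are very free, so $\deg\Delta-(d+1)\geq d$.
\end{proof}

\section{The proof of Theorem \ref{thm:twothirds}}

The divisor $K_B+\Delta$ is big, by \cite{PS17} applied to a log resolution. Moreover
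\[
K_B+c\Delta=(3-3c)\bigl(K_B+\tfrac23\Delta\bigr)+(3c-2)(K_B+\Delta),
\]
and we may assume $c\leq1$. So it is enough to show that $3K_B+2\Delta$ is pseudo-effective.

\begin{proof}[Proof in case \eqref{itm:base}]
If $h$ is a general free curve of minimal degree with respect to an ample class, then $h^*T_B\cong\sO(2)\oplus\sO(1)^{\oplus(r-1)}\oplus\sO^{\oplus(d-r)}$ \cite[IV.2.9--2.10]{Kol96}. Thus $\deg h^*K_B=-(r+1)$, and Theorem \ref{thm:curves} gives
\begin{equation}
\label{eq:minimal}
\deg h^*(3K_B+2\Delta)\geq2r-(r+1)\geq0 .
\end{equation}
Let $B$ have Picard number one. If $K_B$ is nef, there is nothing to prove. Otherwise $B$ is Fano, free curves exist, and $3K_B+2\Delta$ is nef by \eqref{eq:minimal}. If $B$ is rational homogeneous, its cone of curves is spanned by the Schubert curves. They are free, and they have degree one with respect to the sum of the Schubert divisors, which is ample. So \eqref{eq:minimal} applies to each of their classes, and $3K_B+2\Delta$ is again nef.
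\end{proof}

\begin{proof}[Proof in case \eqref{itm:torelli}]
We use only that $U$ carries a variation $\bV$ as in Lemma \ref{lem:hodge} with generically immersive period map.

\emph{Step 1: we may assume that $B$ is rationally connected.}
If $K_B+\frac23\Delta$ is not pseudo-effective, a minimal model program for this klt pair ends with a Mori fiber space $B^+\to T$ \cite{BCHM10}. Let $\hat B$ be a common resolution of $B$ and $B^+$ on which the reduced preimage $\hat\Delta$ of $\Delta$ has simple normal crossings. A general fiber $F$ of $\hat B\to T$ is rationally connected \cite{Zha06}. The divisor $K_F+\frac23\hat\Delta|_F$ pushes forward to an anti-ample divisor on the fiber of $B^+\to T$, so it is not pseudo-effective. The pull-back of $\bV$ to $F\setminus\hat\Delta$ satisfies our assumptions. Thus any counterexample yields a rationally connected one.

\emph{Step 2: the simple factors.}
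Now $B$ is simply connected, so the monodromy group is generated by unipotent elements and its Zariski closure is connected. Let $\fh$ be the Lie algebra of this closure, and $\fg$ that of the generic Mumford--Tate group. By Lemma \ref{lem:hodge}(c) there are decompositions into ideals
\[
\fg=\fh\oplus\fh',\qquad\fh=\fh_1\oplus\dots\oplus\fh_m,
\]
with each $\fh_k$ simple over $\bQ$. The ideal $\fh_k$ defines a subvariation $\bH_k\subseteq\End\bV$, to which Lemma \ref{lem:hodge} applies. Let $\sE_k$ be its Higgs bundle.

The Higgs field $\theta$ of $\bV$ takes values in $\fg^{-1,1}$. The variation defined by $\fh'$ has trivial monodromy, so it is constant by the theorem of the fixed part. The $\fh'$-component of $\theta$ is therefore central. It vanishes, because the center of $\fg$ has type $(0,0)$. So
\[
\theta=\theta_1+\dots+\theta_m,\qquad\theta_k:T_B(-\log\Delta)\to\sE_k .
\]
The Higgs field of $\sE_k$ is $\operatorname{ad}\theta_k$. Hence, over $U$, $\ker\theta_k$ is the kernel of the differential of the period map of $\bH_k$. Also the image of $\theta_k$ is killed by the Higgs field of $\sE_k$, since $\theta\wedge\theta=0$.

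Put $\sT_k=\bigcap_{i\leq k}\ker\theta_i$, so that $\sT_0=T_B(-\log\Delta)$ and $\sT_m=0$. Let $\sQ_k^*$ be the saturation of $\theta_k(\sT_{k-1})$ in $\sE_k$, and let $q_k$ be its rank.

We are free to replace $B$ by a higher model, and $\Delta$ by its reduced preimage if that has simple normal crossings. Indeed, the $\sE_k$ pull back to the new canonical extensions by unipotence, and pseudo-effectivity is preserved by push-forward. So we may assume that the $\sQ_k^*$ are subbundles. Their duals $\sQ_k$ are nef by Lemma \ref{lem:hodge}(a). By Lemma \ref{lem:hodge}(d) we may also assume that there is a tower of projective manifolds
\[
B=B_m\to B_{m-1}\to\dots\to B_0=\text{point},
\]
where $B\to B_k$ has connected fibers and is birational to the Stein factorization of the period map of $\bH_1\oplus\dots\oplus\bH_k$. Its relative tangent sheaf is generically $\sT_k$, so $\dim B_k-\dim B_{k-1}=q_k$. The inclusions $\sT_{k-1}/\sT_k\hookrightarrow\sQ_k^*$ are generically isomorphisms. Taking determinants,
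\begin{equation}
\label{eq:det}
K_B+\Delta-\sum_{k=1}^m\det\sQ_k\quad\text{is effective.}
\end{equation}

\emph{Step 3: induction along the tower.}
Let $Y_k$ be a very general fiber of $B\to B_k$. We prove by descending induction on $k$ that
\begin{equation}
\label{eq:induction}
K_{Y_k}+2\sum_{i>k}\det\sQ_i|_{Y_k}\quad\text{is pseudo-effective.}
\end{equation}
For $k=m$ this is trivial, and so is the step from $k$ to $k-1$ if $q_k=0$. Otherwise we apply Lemma \ref{lem:adjoint} to the map $g$ from $Y_{k-1}$ to its image in $B_k$, with $\sQ=\sQ_k$ and $N=2\sum_{i>k}\det\sQ_i$. We check its two hypotheses.

The first part of (i) is the induction hypothesis. On $Y_k$ the Higgs field of $\bH_k$ vanishes. So $\bH_k$ is unitary there, its local monodromy is trivial, and $\sE_k|_{Y_k}$ is a flat bundle. Near a general point, $\sQ_k^*$ is the tangent space to the image of $Y_{k-1}$ under a local lift of the period map of $\bH_k$. This tangent space is constant along the fibers of that map, which are open pieces of the $Y_k$. Hence $\sQ_k^*|_{Y_k}$ is a flat subbundle, and its determinant is numerically trivial.

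For (ii), let $h:\bP^1\to Y_{k-1}$ pass through a very general point, with $g\circ h$ non-constant. This point is Hodge generic in $U$, so $h^*\bV$ has the same generic Mumford--Tate group as $\bV$. By Lemma \ref{lem:hodge}(c), the monodromy Lie algebra of $h^*\bV$ is a sum of some of the $\fh_i$. The summand $\fh_k$ occurs. If it did not, $h^*\bH_k$ would have finite monodromy, hence constant period map, and $g\circ h$ would be constant. As $\fh_k\otimes\bC$ has no one-dimensional ideal, $h^*\bH_k\otimes\bC$ has no rank one local subsystem. By Lemma \ref{lem:hodge}(b), $h^*\sQ_k^*$ has no line subbundle of degree zero. So the nef bundle $h^*\sQ_k$ on $\bP^1$ is ample.

This proves \eqref{eq:induction}. For $k=0$ it says that $K_B+2\sum_k\det\sQ_k$ is pseudo-effective. By \eqref{eq:det}, so is $K_B+2(K_B+\Delta)=3K_B+2\Delta$.
\end{proof}

\section{Examples}

\begin{example}
\label{ex:sharp}
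Let $E_\lambda$ be the Legendre curve $y^2=x(x-1)(x-\lambda)$, and let $U=(\bA^1\setminus\{0,1\})^d$. The abelian varieties $E_{\lambda_1}\times\dots\times E_{\lambda_d}$ form a family of maximal variation over $U$. The complement of $U$ in $\bP^d$ consists of $2d+1$ hyperplanes. So equality holds in Corollary \ref{cor:projective}, and in Theorem \ref{thm:curves} for lines.

Now let $S_\lambda$ be the Kummer K3 surface of $E_\lambda\times E_\lambda$. The local monodromies of the Legendre family are unipotent up to sign, and they fix the $2$-torsion points. So they act unipotently on
\[
H^2(S_\lambda,\bQ)={\textstyle\bigwedge^2}H^1(E_\lambda\times E_\lambda,\bQ)\oplus\bQ^{16}.
\]
The family $S_{\lambda_1}\times\dots\times S_{\lambda_d}$ over $U\subseteq B=(\bP^1)^d$ thus satisfies both assumptions of Theorem \ref{thm:twothirds}. Here $K_B+\frac23\Delta\equiv0$.
\end{example}

\begin{example}
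\label{ex:counter}
Consider the smooth genus two curves
\[
y^2=x^5+a_2x^3+a_3x^2+a_4x+a_5,
\]
with the action $(x,y,a_i)\mapsto(t^2x,t^5y,t^{2i}a_i)$ of $\bG_m$. The element $t=-1$ acts as the hyperelliptic involution, so it acts trivially on the Kummer K3 surfaces of the Jacobians. Hence $\bG_m/\{\pm1\}$ acts on this family of K3 surfaces, with weights $2,3,4,5$ on the coefficients.

Let $\Delta_0\subseteq\bP(2,3,4,5)$ be the discriminant of the quintic, an irreducible divisor of degree $20$. Let $U$ be the smooth locus of $\bP(2,3,4,5)\setminus\Delta_0$. The action is free over $U$, so the K3 surfaces descend to a smooth projective family over $U$. The map from $U$ to the moduli space of genus two curves is quasi-finite. By the Torelli theorem, the period map is generically immersive and the variation is maximal.

Let $B\to\bP(2,3,4,5)$ be a resolution that is an isomorphism over $U$, with $\Delta=B\setminus U$ a simple normal crossing divisor. The canonical class of $\bP(2,3,4,5)$ has degree $-14$, so $K_B+c\Delta$ pushes forward to a class of degree $20c-14$. Therefore $K_B+c\Delta$ is not big for $c\leq\frac7{10}$, and $K_B+\frac23\Delta$ is not pseudo-effective. So neither the restriction on $B$ in case \eqref{itm:base} of Theorem \ref{thm:twothirds} nor the unipotence in case \eqref{itm:torelli} can be dropped.
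\end{example}

\end{document}
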